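\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}

\DeclareMathOperator{\modd}{mod}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\adm}{adm}
\DeclareMathOperator{\eff}{eff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\gldim}{gl.dim}
\DeclareMathOperator{\CM}{CM}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gr}{Gr}
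\DeclareMathOperator{\ch}{ch}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Lk}{\mathsf{L}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}

\begin{document}

\title[Noncommutative resolutions and simple singularities]{Noncommutative resolutions, Grothendieck groups and simple singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Higher Auslander correspondence recovers an exact category from a functor category of finite global dimension. We use this passage to apply our results on singularities to cluster tilting subcategories. We prove that a complex isolated complete intersection singularity of positive even dimension has a noncommutative resolution if and only if it is a simple hypersurface singularity. We also answer the question of Dao, Iyama, Takahashi and Vial whether a complete Cohen--Macaulay normal domain with finitely generated Grothendieck group has rational singularities. The answer is yes over $\CC$ and no over $\overline{\QQ}$.
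\end{abstract}

\maketitle

\section{Introduction}

A complete Cohen--Macaulay local ring $R$ has {\em finite Cohen--Macaulay type} if the exact category $\CM R$ of maximal Cohen--Macaulay modules has an additive generator $M$. Among complex hypersurface singularities this property characterises the {\em simple} ones, those of type $A$, $D$ or $E$ \cite{Kn,BGS}. The algebra $\End_R(M)$ then has finite global dimension, and Iyama \cite{Iy} extended this fact, which goes back to Auslander, to $n$-cluster tilting modules.

Ebrahimi and Nasr-Isfahani \cite{EN}, building on Henrard, Kvamme and van Roosmalen \cite{HRK}, gave a version for arbitrary exact categories. To an $n$-cluster tilting subcategory $\MM$ of an exact category $\EE$ they attach a category of functors $\modd_{\adm}(\MM)$ of global dimension at most $n+1$, together with functors
\begin{equation}\label{factor}
\EE\overset{\Upsilon}{\longrightarrow}\modd_{\adm}(\MM)\overset{L}{\longrightarrow}\modd_{\adm}(\MM)/\eff(\MM)\simeq\EE
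\end{equation}
whose composition is the identity. Thus an object of $\EE$ can be lifted to a category where it has a finite projective resolution, and then recovered by localisation.

A {\em noncommutative resolution} of $R$ is an algebra $\End_R(M)$ of finite global dimension, where $M$ is a faithful finitely generated module \cite{DITV}. Artinian rings and complete reduced curve singularities always have one \cite{Au,Le}. Let $G_0(R)$ be the Grothendieck group of finitely generated $R$-modules. Dao, Iyama, Takahashi and Vial showed that a noncommutative resolution imposes finiteness conditions on $G_0(R)$, and they posed the following problems \cite[Questions 1.2 and 3.13]{DITV}.
\begin{itemize}
\item[(I)] Determine which rings have a noncommutative resolution.
\item[(II)] Let $R$ be a complete local Cohen--Macaulay normal domain with algebraically closed residue field. Decide whether finite generation of $G_0(R)$ implies that $R$ has rational singularities.
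\end{itemize}

They solved both for complete normal surface singularities, where each of the two properties is equivalent to rationality \cite[Corollary 3.3]{DITV}. In higher dimension they obtained obstructions for standard graded rings from Chow groups of projective varieties \cite[Theorem 3.11]{DITV}. More is known about the much smaller class of crepant noncommutative resolutions \cite{VdB}. Stafford and Van den Bergh \cite{SV} proved that these force rational singularities in characteristic zero, and Dao \cite{Da} proved that isolated hypersurface singularities of even dimension at least four have none.

Our first theorem solves (I) for isolated complete intersection singularities of even dimension. No grading and no crepancy condition is assumed.

\begin{theorema}(Theorem \ref{thA})
Let $R$ be a singular complete local complete intersection with residue field $\CC$, which has an isolated singularity and even dimension $d\geq2$. The following are equivalent.
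\begin{itemize}
\item[(1)] $R$ is a simple hypersurface singularity.
\item[(2)] For some $n\geq1$, the category $\CM R$ has an $n$-cluster tilting subcategory with an additive generator.
\item[(3)] $R$ has a noncommutative resolution.
\item[(4)] Some faithful module-finite $R$-algebra has finite global dimension.
\end{itemize}
\end{theorema}

The proof uses a derived factorisation that resembles \eqref{factor}. Let $X$ be a log resolution of an isolated singularity, with exceptional divisor $E$. We lift perfect complexes on $X$ to the algebra of finite global dimension and then localise away from the singular point. An algebra has no Hochschild homology in negative degrees, and we deduce that
\[
H^q(X,\Omega^p_X(\log E))=0\qquad\text{for all }q>p
\]
(Theorem \ref{vanishing}). This use of Hochschild homology is modelled on the case of varieties with a tilting object, due to Buchweitz and Hille \cite{BH}. For complete intersections the vanishing for $p>0$ gives higher rational singularities in the sense of Friedman and Laza \cite{FL}, and this leads to Theorem A. In odd dimension it shows that the codimension is at most two. We do not obtain a classification in odd dimension.

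Our second theorem answers (II). Call a module $M$ {\em rigid} if $\Ext^1_R(M,M)=0$.

\begin{theoremb}(Theorems \ref{thB1} and \ref{thB2})
\begin{itemize}
\item[(1)] Let $R$ be a complete local Cohen--Macaulay normal domain whose residue field is uncountable, algebraically closed and of characteristic zero. If $G_0(R)$ is finitely generated, then $R$ has rational singularities. It suffices that $G_0(R)\otimes\QQ$ be spanned by rigid modules and countably many further classes.
\item[(2)] There is a three-dimensional complete local Cohen--Macaulay normal domain $R$ with residue field $\overline{\QQ}$ such that $G_0(R)$ is finitely generated and $R$ does not have rational singularities.
\end{itemize}
\end{theoremb}

The singularities in (1) need not be isolated or algebraisable. Together with \eqref{factor}, part (1) shows that such a ring has rational singularities whenever $\CM R$ has an $n$-cluster tilting subcategory with $n\geq2$, even one without an additive generator (Corollary \ref{infinite}). The proof of (1) is geometric: it adapts to local rings Mumford's method of detecting cycles by differential forms \cite{Mum}. The possibility of a counterexample over $\overline{\QQ}$, depending on the Bloch--Beilinson conjectures for K3 surfaces, was raised in \cite[Example 3.14]{DITV}. Our example is unconditional. It uses the vanishing of $\Omega^1_{\overline{\QQ}/\QQ}$ in the way Krishna and Srinivas did for cones over curves \cite{KS}.

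Section 2 collects what we need on exact categories, Hochschild homology and isolated singularities. In Section 3 we derive consequences of \eqref{factor} and prove the derived factorisation. Section 4 contains the vanishing theorem and the proof of Theorem A. Theorem B is proved in Section 5.

\subsection{Notation}
Modules over noncommutative rings are right modules. For an $R$-scheme $X$ and an $R$-algebra or $R$-scheme $S$, the base change is denoted by $X_S$. We write $\Perf$ for the dg category of perfect complexes. An excellent normal domain containing $\QQ$ has {\em rational singularities} if $H^i(X,\OO_X)=0$ for $i>0$, where $X$ is a resolution of its spectrum.

\section{Preliminaries}

In this section we state the known results on which the proof of Theorem A depends.

\subsection{Cluster tilting subcategories}

\begin{definition}
A full subcategory $\MM$ of an exact category $\EE$ is {\em $n$-cluster tilting} if each object of $\EE$ has a right $\MM$-approximation that is a deflation and a left $\MM$-approximation that is an inflation, and
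\begin{align*}
\MM&=\{N\in\EE\mid\Ext^i_{\EE}(\MM,N)=0\text{ for }0<i<n\}\\
&=\{N\in\EE\mid\Ext^i_{\EE}(N,\MM)=0\text{ for }0<i<n\}.
\end{align*}
\end{definition}

Put $\Upsilon(N)=\Hom_{\EE}(-,N)|_{\MM}$. The category $\modd_{\adm}(\MM)$ consists of the cokernels of the maps $\Upsilon(f)$, where $f$ is a morphism of $\MM$ that is admissible in $\EE$. Those for which $f$ can be taken to be a deflation form the subcategory $\eff(\MM)$ of {\em effaceable functors}.

\begin{theorem}[{\cite[Propositions 3.4, 3.15, 3.17 and Theorem 4.5]{EN}}]\label{EN}
Let $\MM$ be an $n$-cluster tilting subcategory of $\EE$.
\begin{itemize}
\item[(1)] With the pointwise exact sequences, $\modd_{\adm}(\MM)$ is an exact category of global dimension at most $n+1$. It has enough projectives, and these are the functors $\Upsilon(M)$ with $M\in\MM$.
\item[(2)] The functor $\Upsilon:\EE\to\modd_{\adm}(\MM)$ is fully faithful. It has an exact left adjoint $L$, which induces an equivalence $\modd_{\adm}(\MM)/\eff(\MM)\simeq\EE$.
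\end{itemize}
\end{theorem}

\subsection{Hochschild homology}
Hochschild homology is taken over $\CC$. For a separated noetherian $\CC$-scheme $Y$ of finite dimension we put $\HH_i(Y)=\HH_i(\Perf Y)$.

\begin{proposition}[\cite{Ke1,Ke2,We}]\label{HH}
The following hold.
\begin{itemize}
\item[(1)] Hochschild homology is functorial for quasi-functors of dg categories and additive on exact triangles of quasi-functors. In particular the tensor product makes $\HH_i(Y)$ a module over $K_0(Y)\otimes\QQ$.
\item[(2)] For a $\CC$-algebra $\Lambda$ we have $\HH_i(\Perf\Lambda)=\HH_i(\Lambda)$. This is zero for $i<0$.
\item[(3)] There are maps $\HH_i(Y)\to\bigoplus_{p-q=i}H^q(Y,\Omega^p_{Y/\CC})$, compatible with pullback, which are isomorphisms if $Y$ is a smooth variety.
\end{itemize}
\end{proposition}

The maps in (3) come from identifying $\HH_*(Y)$ with the hypercohomology of the sheafified Hochschild complex and applying $a_0\otimes\cdots\otimes a_p\mapsto\frac1{p!}a_0\,da_1\wedge\cdots\wedge da_p$. They do not require $Y$ to be of finite type.

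\subsection{Isolated singularities}\label{setting}
Let $Z$ be a normal affine complex variety of dimension $d\geq2$ with a single singular point $x$, and put $U=Z\setminus\{x\}$. Fix a projective resolution $\pi:X\to Z$ which is an isomorphism over $U$ and whose reduced exceptional fibre $E$ is a simple normal crossing divisor. Let $\Lk$ be the link of $x$, and let $X^{\circ}$ be the preimage of a small contractible Stein neighbourhood of $x$. Put
\begin{gather*}
A^{p,q}=H^q(X^{\circ},\Omega_X^p(\log E)),\qquad
B^{p,q}=H^q(X^{\circ},\Omega_X^p(\log E)(-E)),\\
G^{p,q}=H^q(E,\Omega_X^p(\log E)|_E).
\end{gather*}
For $q>0$ the first two groups agree with the algebraic cohomology groups on $X$. There are long exact sequences
\begin{equation}\label{les}
\cdots\to A^{p,q-1}\to G^{p,q-1}\to B^{p,q}\to A^{p,q}\to G^{p,q}\to\cdots.
\end{equation}
The next facts are due mainly to Steenbrink and to Goresky and MacPherson. We quote them from \cite[Section 2]{FL}.

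\begin{proposition}\label{hodge}
The following hold.
\begin{itemize}
\item[(1)] $B^{p,q}=0$ for $p+q>d$. Dually, $H^q_E(X,\Omega^p_X(\log E))=0$ for $p+q<d$.
\item[(2)] There is a spectral sequence with $E_1^{p,q}=B^{p,q}$ which converges to zero.
\item[(3)] The complex $\Omega_X^{\bullet}(\log E)$ on $X^\circ$ computes $H^*(\Lk,\CC)$, and restriction to $E$ is an isomorphism on hypercohomology. The stupid filtration of the restricted complex induces the Hodge filtration $F$, and $G^{p,q}=\Gr^p_FH^{p+q}(\Lk,\CC)$. Moreover $\dim G^{p,q}=\dim G^{d-p,d-1-q}$.
\item[(4)] For $m<d$ the map $H^m(E)\to H^m(\Lk)$ is a surjection of mixed Hodge structures. Thus $H^m(\Lk)$ has weights at most $m$, and for $p+q<d$ the map
\[
H^q\bigl(E,\Omega^p_X/\Omega_X^p(\log E)(-E)\bigr)\longrightarrow G^{p,q}
\]
obtained by applying $\Gr_F^p$ is surjective.
\end{itemize}
\end{proposition}

\section{Functor categories of finite global dimension}

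We first apply Theorem \ref{EN} to Cohen--Macaulay modules. The second statement below is well known; see \cite{Iy}, and \cite{Le} for $n=1$.

\begin{proposition}\label{ct}
Let $R$ be a complete Cohen--Macaulay local ring of dimension $d\geq1$ and let $\MM$ be an $n$-cluster tilting subcategory of $\CM R$.
\begin{itemize}
\item[(1)] The objects of $\MM$ generate $G_0(R)$.
\item[(2)] If $\MM=\add M$, then $\End_R(M)$ is a noncommutative resolution of $R$.
\end{itemize}
\begin{proof}
(1) For $N\in\CM R$, apply $L$ to a finite projective resolution of $\Upsilon(N)$. The result is a finite resolution of $N$ by objects of $\MM$. The group $G_0(R)$ is generated by $\CM R$, because $d$-th syzygies are maximal Cohen--Macaulay.

(2) A deflation onto $R$ splits, so $R\in\MM$ and $M$ is faithful. A finitely generated $\End_R(M)$-module $F$ has a projective resolution $\Upsilon(M_{\bullet})$ with $M_i\in\MM$. Evaluating at $R$ shows that $M_\bullet$ is exact in positive degrees. By the depth lemma $N=\Ker(M_d\to M_{d-1})$ belongs to $\CM R$. The $(d+1)$-st syzygy of $F$ is $\Upsilon(N)$, which has projective dimension at most $n+1$. Hence $\gldim\End_R(M)\leq d+n+2$.
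\end{proof}
\end{proposition}

We now give a derived factorisation that resembles \eqref{factor}. In the proof, $\Phi$ plays the role of $\Upsilon$ and $\Psi$ that of $L$. The functor $\Psi$ annihilates the modules supported outside $V$, as $L$ annihilates the effaceable functors.

\begin{proposition}\label{derived}
Let $R$ be a noetherian domain of finite dimension containing $\CC$, and let $\Lambda$ be a faithful module-finite $R$-algebra of finite global dimension. Let $g:Y\to\Spec R$ be a proper morphism which is an isomorphism over a nonempty regular open subset $V$. Then the restriction map $\HH_i(Y)\to\HH_i(V)$ is zero for $i<0$.
\begin{proof}
The underived pullback $g^*\Lambda$ is a coherent $\OO_Y$-module with a commuting right action of $\Lambda$. For $F\in\Perf Y$ put
\[
\Phi(F)=\mathbf{R}\Gamma(Y,F\otimes^{\mathbf{L}}_{\OO_Y}g^*\Lambda).
\]
Since $g$ is proper, this complex of $\Lambda$-modules has bounded and finitely generated cohomology. It is perfect because $\gldim\Lambda<\infty$. For $P\in\Perf\Lambda$, let $\Psi(P)$ be the restriction to $V$ of the underlying complex of $R$-modules. It is perfect because $V$ is regular. We obtain quasi-functors
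\[
\Perf Y\overset{\Phi}{\longrightarrow}\Perf\Lambda\overset{\Psi}{\longrightarrow}\Perf V,
\]
and base change to $V$ gives an isomorphism of quasi-functors $\Psi\Phi(F)\simeq F|_V\otimes^{\mathbf{L}}\Lambda|_V$.

Let $\gamma\in\HH_i(Y)$ with $i<0$. By Proposition \ref{HH}(2) we have $\Phi_*\gamma=0$, so $[\Lambda|_V]\cdot\gamma|_V=0$. The sheaf $\Lambda|_V$ has positive rank. The scheme $V$ is connected, quasi-affine, noetherian and of finite dimension, so elements of rank zero in $K_0(V)$ are nilpotent \cite[Expos\'e VI]{SGA6}. Therefore $[\Lambda|_V]$ is a unit of $K_0(V)\otimes\QQ$, and $\gamma|_V=0$.
\end{proof}
\end{proposition}

\begin{corollary}\label{restriction}
In the setting of Subsection \ref{setting}, suppose that $R=\widehat{\OO}_{Z,x}$ has a faithful module-finite algebra of finite global dimension. Then $H^q(X,\Omega^p_X)\to H^q(U,\Omega^p_U)$ is zero for $q>p$.
\begin{proof}
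Let $\theta\in H^q(X,\Omega^p_X)$. By Proposition \ref{HH}(3) it is the image of a class in $\HH_{p-q}(X)$. Pull this class back to $X_R$ and apply Proposition \ref{derived} with $V=U_R$, the punctured spectrum of $R$. It follows that $\theta$ maps to zero in $H^q(V,\Omega^p_{V/\CC})$.

The universal derivation of $\OO(Z)$ extends by continuity to a derivation $R\to\Omega^1_Z\otimes_{\OO(Z)}R$. Hence the canonical map $\Omega^p_Z\to\Omega^p_Z\otimes_{\OO(Z)}R$ factors through an $R$-linear map from $\Omega^p_{R/\CC}$. By flat base change, $\theta$ maps to zero in $H^q(U,\Omega^p_U)\otimes_{\OO(Z)}R$. Since $q>0$, we have $H^q(U,\Omega^p_U)=H^{q+1}_x(Z,\Omega^p_Z)$. Each element of this module is killed by a power of the ideal of $x$, so tensoring with $R$ does not change it. Thus $\theta|_U=0$.
\end{proof}
\end{corollary}

\section{Complete intersections}

In this section we turn Corollary \ref{restriction} into a vanishing theorem and use it to prove Theorem A.

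\begin{theorem}\label{vanishing}
In the setting of Subsection \ref{setting}, suppose that $\widehat{\OO}_{Z,x}$ has a faithful module-finite algebra of finite global dimension. Then
\[
H^q(X,\Omega^p_X(\log E))=0\qquad\text{for all }q>p.
\]
For $m<d$, the Hodge structure $H^m(\Lk,\QQ)$ is zero if $m$ is odd and is pure of type $(m/2,m/2)$ if $m$ is even.
\begin{proof}
{\em Step 1: $A^{p,q}=0$ if $q>p$ and $p+q<d$.} Put $\mathcal{Q}=\Omega^p_X(\log E)/\Omega^p_X$. By Proposition \ref{hodge}(4) and the exact sequence
\[
0\to\Omega^p_X/\Omega^p_X(\log E)(-E)\to\Omega^p_X(\log E)|_E\to\mathcal{Q}\to0,
\]
the map $G^{p,q}\to H^q(\mathcal{Q})$ is zero. The map $A^{p,q}\to H^q(\mathcal{Q})$ factors through it. Hence the first arrow in
\[
H^q(X,\Omega^p_X)\longrightarrow A^{p,q}\longrightarrow H^q(U,\Omega^p_U)
\]
is surjective. The second is injective by Proposition \ref{hodge}(1), and the composition is zero by Corollary \ref{restriction}.

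{\em Step 2: $G^{p,q}=0$ if $q>p$.} Let $m<d$. By Step 1 we have $A^{p,m-p}=0$ for $p<m/2$, so the map
\begin{equation}\label{onto}
\mathbb{H}^m\bigl(X^{\circ},\Omega_X^{\geq\lceil m/2\rceil}(\log E)\bigr)\longrightarrow H^m(\Lk,\CC)
\end{equation}
is surjective. Its image lies in $F^{\lceil m/2\rceil}$. Every Hodge type $(a,b)$ of $H^m(\Lk)$ therefore satisfies $a\geq m/2$, and by symmetry $b\geq m/2$. Since $a+b\leq m$, we get $a=b=m/2$. This proves the statement about the link, and it shows that $G^{p,q}=0$ if $p+q<d$ and $p\neq q$. By the duality in Proposition \ref{hodge}(3), also $G^{p,q}=0$ if $p+q\geq d$ and $p\neq q+1$.

{\em Step 3: $B^{p,q}=0$ if $q>p$ and $p+q\geq d-1$.} First let $p+q=d-1$. By Step 1 and \eqref{les}, it suffices to see that $A^{p,q-1}\to G^{p,q-1}$ is surjective. If $q-1>p$, the target is zero by Step 2. If $q-1=p$, lift an element of $G^{p,p}$ to $H^{2p}(\Lk,\CC)$ and then along \eqref{onto} with $m=2p$. The image of this lift in $A^{p,p}$ is a preimage of the given element.

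Next let $p+q=d$, and consider the spectral sequence of Proposition \ref{hodge}(2). The differentials leaving position $(p,q)$ end in total degree $d+1$, where all terms vanish. Those arriving at $(p,q)$ start at positions $(p-s,q+s-1)$ with $s\geq1$, where the terms vanish by the previous paragraph. Thus $B^{p,q}=E_\infty^{p,q}=0$. The case $p+q>d$ is Proposition \ref{hodge}(1).

By \eqref{les}, Steps 2 and 3 give $A^{p,q}=0$ for $q>p$ and $p+q\geq d$. Together with Step 1 this completes the proof.
\end{proof}
\end{theorem}

Suppose now that $Z$ is a local complete intersection of codimension $r$ in a smooth variety of dimension $d+r$, and that its ideal at $x$ lies in the square of the maximal ideal. Let $\widetilde\alpha(Z)$ be its minimal exponent \cite{CDMO}. We use the following results.
\begin{itemize}
\item[(a)] If $q>0$ and $p+q<d-1$, then $A^{p,q}=0$ \cite[Theorem 2.9]{FL}.
\item[(b)] Let $\ell\geq0$. The variety $Z$ has $\ell$-rational singularities if and only if $A^{p,q}=0$ for all $p\leq\ell$ and $q>0$ \cite[Theorem 1.4]{FL}. This holds if and only if $\widetilde\alpha(Z)>\ell+r$ \cite[Theorem 1.1]{CDM}.
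\item[(c)] We have $\widetilde\alpha(Z)\leq(d+r)/2$ \cite[Theorem 1.2]{CDMO}.
\end{itemize}

\begin{proposition}\label{bound}
Let $R$ be a complete local complete intersection with residue field $\CC$ and an isolated singularity, of dimension $d\geq2$ and embedding dimension $d+r$ with $r\geq1$. Suppose that some faithful module-finite $R$-algebra has finite global dimension. Then $r=1$ if $d$ is even, and $r\leq2$ if $d$ is odd. If $r=1$, the minimal exponent of $R$ is greater than $\lfloor d/2\rfloor$.
\begin{proof}
The ring $R$ is normal by Serre's criterion. Isolated singularities are algebraisable \cite[Theorem 3.8]{Ar}, so $R=\widehat{\OO}_{Z,x}$ with $Z$ as above. Put $\ell=\lfloor d/2\rfloor-1$, and let $p\leq\ell$ and $q>0$. If $q>p$, then $A^{p,q}=0$ by Theorem \ref{vanishing}. If $q\leq p$, then $p+q\leq d-2$, and $A^{p,q}=0$ by (a). By (b) and (c),
\[
\lfloor d/2\rfloor-1+r<\widetilde\alpha(Z)\leq\frac{d+r}{2}.
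\]
This gives $r<2$ for even $d$ and $r<3$ for odd $d$. The first inequality gives the last assertion.
\end{proof}
\end{proposition}

\begin{theorem}\label{thA}
Let $R$ be a singular complete local complete intersection with residue field $\CC$, which has an isolated singularity and even dimension $d\geq2$. The following are equivalent.
\begin{itemize}
\item[(1)] $R$ is a simple hypersurface singularity.
\item[(2)] For some $n\geq1$, the category $\CM R$ has an $n$-cluster tilting subcategory with an additive generator.
\item[(3)] $R$ has a noncommutative resolution.
\item[(4)] Some faithful module-finite $R$-algebra has finite global dimension.
\end{itemize}
\begin{proof}
Simple singularities have finite Cohen--Macaulay type \cite{Kn}, so (1) implies (2) with $n=1$. Proposition \ref{ct} shows that (2) implies (3), and (3) is a special case of (4).

Assume (4). By Proposition \ref{bound}, $R$ is defined by one function of $d+1$ variables, with minimal exponent greater than $d/2$. An isolated hypersurface singularity which is not simple deforms to one of the parabolic singularities $P_8$, $X_9$, $J_{10}$ in the same number of variables \cite[Section 15]{AGV}. These are weighted homogeneous of degree one. Their weights are respectively
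\[
(\tfrac13,\tfrac13,\tfrac13),\qquad(\tfrac12,\tfrac14,\tfrac14),\qquad(\tfrac12,\tfrac13,\tfrac16),
\]
followed by $d-2$ weights equal to $\frac12$. Their minimal exponent is the sum of the weights, which is $d/2$. The minimal exponent of a singularity is at most that of any singularity to which it deforms \cite{St}. Hence $R$ is simple.
\end{proof}
\end{theorem}

\begin{remark}
The cones over a smooth cubic surface and over a smooth intersection of two quadrics in $\mathbb{P}^4$ have noncommutative resolutions \cite[Section 7]{VdB}. So the parity assumption in Theorem \ref{thA} is needed, and the bound $r\leq2$ in Proposition \ref{bound} is attained.
\end{remark}

\section{Grothendieck groups}

In this section we prove Theorem B and apply it to cluster tilting subcategories which need not have an additive generator.

\subsection{Cycles and derivations}
Let $Y$ be a regular scheme, quasi-projective over a complete local ring containing $\QQ$, and let $j\geq1$. Bloch's formula identifies $\CH^j(Y)$ with $H^j(Y,\mathcal{K}^M_j)$, where $\mathcal{K}_j^M$ is the Milnor $K$-sheaf \cite{Kerz}. We use it to pull back cycle classes. The map $d\log:\mathcal{K}^M_j\to\Omega^j_{Y/\QQ}$ gives the usual cycle class in $H^j(Y,\Omega^j_{Y/\QQ})$. Contracting the class of $z\in\CH^j(Y)$ with derivations $\xi_1,\dots,\xi_j$ of $\OO_Y$ gives an element
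\[
\langle z;\xi_1,\dots,\xi_j\rangle\in H^j(Y,\OO_Y).
\]
It is additive in each argument. It commutes with pullback along $g:Y'\to Y$ if the derivations $\xi_i'$ used on $Y'$ satisfy $\xi_i'g^*=g^*\xi_i$.

For an integral closed subscheme $W$ of codimension $j$, the element $\langle W;\xi_1,\dots,\xi_j\rangle$ has a natural lift to $H^j_W(Y,\OO_Y)$. On an open set where $W$ is cut out by a regular sequence $h_1,\dots,h_j$, the class of $W$ is represented, up to a universal sign, by the \v{C}ech cocycle $\{h_1,\dots,h_j\}$. So on this set the lift is the generalised fraction
\begin{equation}\label{fraction}
\pm\begin{bmatrix}\det(\xi_ih_l)\\ h_1,\dots,h_j\end{bmatrix}.
\end{equation}
Since $Y$ is Cohen--Macaulay, an element of $H^j_W(Y,\OO_Y)$ is determined by its germ at the generic point of $W$.

\begin{lemma}\label{zero}
We have $\langle z;\xi_1,\dots,\xi_j\rangle=0$ in each of the following cases.
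\begin{itemize}
\item[(1)] $z=[W]$, and some $\xi_i$ preserves the ideal of $W$.
\item[(2)] $z=[W]$, and $W$ lies on a regular divisor whose ideal is preserved by every $\xi_i$.
\item[(3)] $z=\ch_j(\mathcal{F})$ for a coherent sheaf $\mathcal{F}$ with an additive endomorphism $\nabla$ such that $\nabla(fs)=f\nabla(s)+\xi_1(f)s$.
\end{itemize}
\begin{proof}
Use \eqref{fraction} at the generic point of $W$. In case (1), a row of the matrix $(\xi_ih_l)$ has entries in $(h_1,\dots,h_j)$. In case (2) we can take for $h_1$ an equation of the divisor, and then a column has this property. In both cases the fraction vanishes.

In case (3), the class of $\ch_j(\mathcal{F})$ is, up to sign, the trace of the $j$-th power of the Atiyah class of $\mathcal{F}$, divided by $j!$ (see \cite[Chapter V]{Il}). Contraction of the Atiyah class with $\xi_i$ gives the class $a_i\in\Ext^1(\mathcal{F},\mathcal{F})$ of the extension $\mathcal{F}\oplus\mathcal{F}$ with multiplication
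\begin{equation}\label{jet}
f\cdot(s,s')=(fs,\ fs'+\xi_i(f)s).
\end{equation}
Hence $\langle z;\xi_1,\dots,\xi_j\rangle$ is a linear combination of traces of the products of $a_1,\dots,a_j$ in all possible orders. A map $\nabla$ as in (3) is the same as a splitting of \eqref{jet} for $i=1$, so $a_1=0$.
\end{proof}
\end{lemma}

\subsection{Uncountable residue fields}
Let $k$ be an uncountable algebraically closed field of characteristic zero. Let $R=k[[x_1,\dots,x_e]]/I$ be a Cohen--Macaulay normal domain with maximal ideal $\mm$. By Hironaka's theorem there are a projective resolution $\pi:X\to\Spec R$ and a simple normal crossing divisor $D\subset X$ such that $\pi$ is an open immersion on $X\setminus D$. The homomorphism from $R$ to a power series ring $R[[T]]=R[[T_1,\dots,T_j]]$ is regular, so $X_{R[[T]]}$ is a regular scheme.

\begin{lemma}\label{family}
Suppose that $R$ does not have rational singularities. Then there are $j\geq1$ and $z\in\CH^j(X_{R[[T]]})$ such that the restriction of
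$\langle z;\partial/\partial T_1,\dots,\partial/\partial T_j\rangle$
to $T=0$ is a nonzero element of $H^j(X,\OO_X)$.
\begin{proof}
{\em Step 1: the degree $j$.} Let $\pp$ be minimal in the support of $\bigoplus_{i>0}H^i(X,\OO_X)$. Let $c$ be its height, put $Y=X_{R_\pp}$, and let $Y_0$ be the closed fibre of $Y$. The cone of $R_\pp\to\mathbf{R}\Gamma(Y,\OO_Y)$ has cohomology of finite length. Taking local cohomology gives exact sequences
\[
H^i_{Y_0}(Y,\OO_Y)\to H^i(Y,\OO_Y)\to H^{i+1}_{\pp}(R_\pp)\qquad(i>0).
\]
The left term vanishes for $i<c$ by Grauert--Riemenschneider vanishing, which holds in this generality by \cite{Mur}. The right term vanishes for $i<c-1$ because $R$ is Cohen--Macaulay. The middle term vanishes for $i\geq c$ because $\dim Y_0\leq c-1$. Hence $j=c-1$ is positive and $H^j(Y,\OO_Y)\neq0$.

{\em Step 2: a curve and normal vector fields.} Embed $Y$ in a projective space over $R_\pp$ so that $H^i(Y,\OO_Y(m))=0$ for all $i,m>0$. Partition $Y_0$ into finitely many smooth locally closed subvarieties. By Bertini's theorem over the residue field of $R_\pp$, there are $j$ linear forms whose common zero scheme $V\subset Y$ misses the strata of dimension less than $j$ and meets the others transversally. At each closed point of $V$ these forms are part of a regular system of parameters of $Y$. So $V$ is regular of codimension $j$, and it is finite over $R_\pp$.

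The dual of the Koszul resolution of the ideal sheaf $\mathcal{I}_V$ lies in degrees $0,\dots,j-1$, and its terms have no higher cohomology. Thus $\Ext^j(\mathcal{I}_V,\OO_Y)=0$. Writing $\mathcal{N}$ for the normal bundle of $V$, we see that
\[
\delta:H^0(V,\textstyle\bigwedge^j\mathcal{N})=\Ext^j(\OO_V,\OO_Y)\longrightarrow H^j(Y,\OO_Y)
\]
is surjective. Replace $V$ by a connected component on which $\delta$ is nonzero.

The scheme $V$ is semilocal, so it lies in an affine open subset $\Spec C'$ of $X$. Multiply the generators of the $R$-algebra $C'$ by elements of $R\setminus\pp$ so that their images in $\OO(V)$ become integral over $R$. They then generate a subalgebra $C$ with $C[1/a]=C'[1/a]$ for some $a\in R\setminus\pp$. Let $\psi:C\to B$ be the surjection onto its image in $\OO(V)$. The ring $B$ is a domain, finite over $R$, and $B_\pp=\OO(V)$.

Consider the $k$-derivations $\xi$ of $C_\pp$ which satisfy the chain rule $\xi(f)=\sum_i(\partial f/\partial x_i)\xi(x_i)$ for $f\in k[[x_1,\dots,x_e]]$. Since $C_\pp$ and $V$ are regular, they map onto $H^0(V,\mathcal{N})$. This is the Jacobian criterion for algebras of finite type over a power series ring in characteristic zero \cite[Section 40]{Ma}. Choose such derivations with $\delta(\xi_1\wedge\cdots\wedge\xi_j)\neq0$. By the chain rule, $\xi_i(C)$ lies in a finitely generated $C$-submodule of $C_\pp$. After multiplying by elements of $R\setminus\pp$, we may assume that $\xi_i(C)\subset C$.

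{\em Step 3: moving the curve.} The derivation $\sum T_i\xi_i$ of $C[[T]]$ exponentiates to an automorphism. Let $\varphi$ be the composition
\[
C\otimes_RR[[T]]\longrightarrow C[[T]]\xrightarrow{\exp(\sum T_i\xi_i)}C[[T]]\overset{\psi}{\longrightarrow}B[[T]].
\]
Modulo $T$ it equals $\psi$. By the complete form of Nakayama's lemma, $\varphi$ makes $B[[T]]$ a finite $R[[T]]$-module, generated by images of elements of $C$. In particular $\varphi$ is surjective. It defines an integral subscheme of $X_{R[[T]][1/a]}$, which is closed because it is finite over $R[[T]][1/a]$. Let $W$ be its closure in $X_{R[[T]]}$. The inverse image of $W$ under the map $Y\to X_{R[[T]]}$ given by $T=0$ is $V$.

Let $h_1,\dots,h_j\in\Ker\psi$ generate the ideal of $V$ at a point $v\in V$. Then $\varphi(h_l-\sum_iT_i\xi_ih_l)\in(T)^2$. Since $\varphi$ is surjective, there are $\widetilde h_l\in\Ker\varphi$ with
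\[
\widetilde h_l\equiv h_l-\textstyle\sum_iT_i\,\xi_ih_l\pmod{(T)^2}.
\]
The sequence $T$ is regular on $B[[T]]$, so by Nakayama's lemma the $\widetilde h_l$ generate the ideal of $W$ near $v$. They are part of a regular system of parameters there, and $W$ has codimension $j$. By \eqref{fraction}, the pullback to $Y$ of $\langle W;\partial/\partial T_1,\dots,\partial/\partial T_j\rangle$ comes from the element of $H^j_V(Y,\OO_Y)$ which is locally
\[
\pm\begin{bmatrix}\det(\xi_ih_l)\\ h_1,\dots,h_j\end{bmatrix}.
\]
The pullback is therefore $\pm\delta(\xi_1\wedge\cdots\wedge\xi_j)\neq0$, and we take $z=[W]$.
\end{proof}
\end{lemma}

\begin{theorem}\label{thB1}
If $G_0(R)\otimes\QQ$ is spanned by the classes of rigid modules and countably many further classes, then $R$ has rational singularities. In particular this holds if $G_0(R)$ is finitely generated.
\begin{proof}
Suppose that $R$ does not have rational singularities. Take $j$ and $z$ as in Lemma \ref{family} and put $H=H^j(X,\OO_X)$.

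{\em Step 1: a smooth family.} By Popescu's theorem \cite{Po}, $R[[T]]$ is a filtered colimit of smooth $R$-algebras. The cohomology of $\mathcal{K}^M_j$ commutes with this colimit. Hence $z$ is the pullback of a class $z'\in\CH^j(X_\Sigma)$, where $\Sigma$ is a smooth affine $R$-scheme. Setting $T=0$ gives a section $\tau$ of $\Sigma$. The relative cycle class of $z'$ lies in
\[
H^j(X_\Sigma,\Omega^j_{X_\Sigma/X})=H\otimes_R\Omega^j_{\Sigma/R},
\]
and its image in $H\otimes_R\tau^*\Omega^j_{\Sigma/R}$ is nonzero by Lemma \ref{family}. Shrink $\Sigma$ around $\tau$ so that it has \'etale coordinates $w_1,\dots,w_s$ over $R$. After renumbering them, the element
\[
\varepsilon=\langle z';\partial/\partial w_1,\dots,\partial/\partial w_j\rangle\in H\otimes_R\OO(\Sigma)
\]
satisfies $\tau^*\varepsilon\neq0$. Choose $N$ with $\tau^*\varepsilon\notin\mm^NH$.

Let $\Sigma_0$ be the closed fibre of $\Sigma$. \'Etale algebras lift uniquely along nilpotent ideals, so $\OO(\Sigma)/\mm^N\OO(\Sigma)\cong(R/\mm^N)\otimes_k\OO(\Sigma_0)$ as algebras over $(R/\mm^N)[w]$. Thus $\varepsilon$ reduces to a nonzero regular function $\overline\varepsilon$ on $\Sigma_0$ with values in the finite-dimensional vector space $H/\mm^NH$.

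{\em Step 2: derivations of the ground field.} Let $M_1,M_2,\dots$ be modules which, together with the rigid ones, span $G_0(R)\otimes\QQ$. Choose cycles representing $z'$ and the classes $\ch_j(\pi^*M_i)$. Choose polynomial equations over $k[[x_1,\dots,x_e]]$ for $R$, $X$ and $\Sigma$, for the components of $D$, and for the components of these cycles. We include $w_1,\dots,w_s$ among the variables used for $\Sigma$. All coefficients of these equations lie in a countable subfield $k_0\subset k$.

A $k_0$-derivation $\partial$ of $k$ acts on power series and polynomials coefficientwise, and it kills the chosen equations. It therefore induces derivations of $R$ and $\OO_X$, again written $\partial$, and a derivation $\widetilde\partial$ of $\OO_{X_\Sigma}$ with $\widetilde\partial w_l=0$. They preserve the ideals of all the chosen subschemes. We claim that
\begin{equation}\label{allzero}
\langle y;\partial_1,\dots,\partial_j\rangle=0
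\end{equation}
for all $y\in\CH^j(X)$ and all $k_0$-derivations $\partial_1,\dots,\partial_j$ of $k$.

The map $\ch_j:K_0(X)\otimes\QQ\to\CH^j(X)\otimes\QQ$ is surjective. The group $G_0(R)$ maps onto $K_0(X\setminus D)$. By the localisation sequence, $K_0(X)\otimes\QQ$ is spanned by sheaves supported on $D$, the sheaves $\pi^*M_i$, and the sheaves $\pi^*M$ with $M$ rigid. For a sheaf supported on $D$, the class $\ch_j$ is represented by a cycle on $D$, and Lemma \ref{zero}(2) applies. For $\pi^*M_i$ we use Lemma \ref{zero}(1). If $M$ is rigid, the extension \eqref{jet} of $M$ defined by $\partial_1$ splits. A splitting gives a map $\nabla$ on $M$, and $\partial_1\otimes1+1\otimes\nabla$ is an endomorphism of $\pi^*M$ as in Lemma \ref{zero}(3). This proves \eqref{allzero}.

{\em Step 3: a general member of the family.} The locus $\overline\varepsilon\neq0$ is a nonempty open subset of $\Sigma_0$, so its image in $\mathbb{A}^s_k$ is open and nonempty. Since $k$ is uncountable, this locus contains a $k$-point whose coordinates $\lambda_1,\dots,\lambda_s$ are algebraically independent over $k_0$. By Hensel's lemma the point lifts to a section $\sigma$ of $\Sigma$ with $\sigma^*w_l=\lambda_l$. By uniqueness of such lifts, $\sigma^*\varepsilon$ reduces modulo $\mm^N$ to the value of $\overline\varepsilon$ at the point. Hence $\sigma^*\varepsilon\neq0$.

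Choose $k_0$-derivations $\partial_1,\dots,\partial_j$ of $k$ with $\partial_i\lambda_l=\delta_{il}$. Then
\[
\partial_i\circ\sigma^*=\sigma^*\circ(\widetilde\partial_i+\partial/\partial w_i)
\]
on $\OO_{X_\Sigma}$. Indeed, both sides are derivations along $\sigma$, they agree on $\OO_X$ and on the $w_l$, and $X_\Sigma$ is \'etale over $\mathbb{A}^s_X$. Consequently
\[
\langle\sigma^*z';\partial_1,\dots,\partial_j\rangle
=\sigma^*\langle z';\widetilde\partial_1+\partial/\partial w_1,\dots,\widetilde\partial_j+\partial/\partial w_j\rangle.
\]
Expand the right side. Every term containing some $\widetilde\partial_i$ vanishes by Lemma \ref{zero}(1). What remains is $\sigma^*\varepsilon\neq0$, which contradicts \eqref{allzero}.
\end{proof}
\end{theorem}

\begin{corollary}\label{infinite}
If $\CM R$ has an $n$-cluster tilting subcategory for some $n\geq2$, then $R$ has rational singularities.
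\begin{proof}
The objects of the subcategory are rigid, and they generate $G_0(R)$ by Proposition \ref{ct}(1). Now apply Theorem \ref{thB1}.
\end{proof}
\end{corollary}

\subsection{A counterexample over the algebraic numbers}
Let $k=\overline{\QQ}$. Let $S$ be the Godeaux surface over $k$, the quotient of the quintic $x_1^5+x_2^5+x_3^5+x_4^5=0$ by the free action $x_i\mapsto\zeta^ix_i$ of the fifth roots of unity. Its canonical bundle $\omega$ is ample, and $H^1(S,\OO_S)=H^2(S,\OO_S)=0$. Inose and Mizukami \cite{IM} proved that $\CH_0(S_\CC)=\mathbb{Z}$.

\begin{theorem}\label{thB2}
Let $R$ be the completion of $\bigoplus_{m\geq0}H^0(S,\omega^m)$ at its irrelevant ideal. Then $R$ is a three-dimensional Cohen--Macaulay normal domain with residue field $\overline{\QQ}$. It does not have rational singularities, and $G_0(R)$ is finitely generated.
\begin{proof}
The section ring of an ample line bundle on $S$ is a normal domain of dimension three. It is Cohen--Macaulay here because $H^1(S,\omega^m)=0$ for all $m\in\mathbb{Z}$. For $m=0,1$ this follows from $H^1(S,\OO_S)=0$ and Serre duality, and for the other $m$ from Kodaira vanishing. These properties pass to the completion.

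Let $X$ be the base change to $R$ of $\Spec_S\bigoplus_{m\geq0}\omega^m$. It is a resolution of $\Spec R$ with exceptional divisor $S$, and it is an isomorphism over the punctured spectrum $U$. The group $H^2(X,\OO_X)$ contains $H^2(S,\omega)=k$, so $R$ does not have rational singularities.

The group $K_0(X)$ maps onto $K_0(U)=G_0(R)/\mathbb{Z}[k]$. It remains to show that $K_0(X)$ is finitely generated. The group $\CH_0(S)$ injects into $\CH_0(S_\CC)$, since $k$ is algebraically closed. The Picard group of $S$ is finitely generated, since $H^1(S,\OO_S)=0$. Hence $K_0(S)$ is finitely generated, and it suffices to prove that $K_0(X)\to K_0(S)$ is injective.

Let $S_n\subset X$ be the divisor $nS$. Then $\OO_{S_n}=\OO_S\oplus\mathcal{J}$ with $\mathcal{J}=\bigoplus_{0<m<n}\omega^m$. Let $\mathcal{K}_i$ be the sheaves of relative $K$-groups of the pair $(S_n,S)$. As $\mathcal{J}$ is nilpotent, $\mathcal{K}_i=0$ for $i\leq0$, and the logarithm gives $\mathcal{K}_1\cong\mathcal{J}$. By \cite{Bl}, or by Goodwillie's theorem \cite{Go}, there is a natural isomorphism
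\[
\mathcal{K}_2\cong\Ker(\Omega^1_{S_n/\QQ}\to\Omega^1_{S/\QQ})/d\mathcal{J}.
\]
Since $k$ is algebraic over $\QQ$, these differentials may be taken over $k$. Locally $\OO_{S_n}=\OO_S[t]/(t^n)$, and the kernel above is
\[
\bigoplus_{0<m<n}\bigl(t^m\Omega^1_{S/k}\oplus\OO_S\,t^{m-1}dt\bigr).
\]
The formula $d(ft^m)=t^mdf+mft^{m-1}dt$ shows that the natural map $\mathcal{J}\otimes_{\OO_S}\Omega^1_{S/k}\to\mathcal{K}_2$ is an isomorphism. We have seen that $H^1(S,\mathcal{K}_1)=0$. By Akizuki--Nakano vanishing $H^2(S,\Omega^1_{S/k}\otimes\omega^m)=0$ for $m>0$, so $H^2(S,\mathcal{K}_2)=0$. Since $\dim S=2$, the Zariski descent spectral sequence \cite{TT} gives $K_0(S_n,S)=0$. Thus $K_0(S_n)\to K_0(S)$ is injective for every $n$.

Finally, pro-descent for abstract blow-ups \cite[Theorem A]{KST} gives an isomorphism of pro-groups
\[
\{K_0(R,\mm^n)\}_n\cong\{K_0(X,S_n)\}_n,
\]
where $\mm$ is the maximal ideal of $R$. The groups on the left are zero, because $K_1(R)\to K_1(R/\mm^n)$ is surjective and $K_0(R)\to K_0(R/\mm^n)$ is bijective. So $K_0(X,S_n)\to K_0(X,S)$ is zero for some $n$. For this $n$ the map $K_0(X,S_n)\to K_0(X)$ is zero, and $K_0(X)\to K_0(S_n)$ is injective. Therefore $K_0(X)\to K_0(S)$ is injective.
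\end{proof}
\end{theorem}

By Theorem \ref{thB1}, the same construction over $\CC$ gives a ring whose Grothendieck group has uncountable rank.

\end{document}
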